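# Efficiency in local differential privacy with vector parameters and arbitrary interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the exact local asymptotic minimax risk for estimating a smooth function of a $p$-dimensional parameter under $\alpha$-local differential privacy. The result holds for every $p$, every $\alpha>0$ and general subconvex losses. The lower bound covers fully interactive protocols, in which each individual may answer any number of adaptively chosen queries. It is attained at all parameter values simultaneously by a two-step procedure, provided that the model is identifiable and continuously differentiable in $L_1$ with a nondegenerate derivative. A convolution theorem identifies the set of asymptotic covariance matrices of regular private estimators. Local asymptotic mixed normality, on which the existing scalar theory rests, is shown to fail in general. We replace it by a quadratic expansion whose random information matrix is asymptotically that of a single private mechanism. As applications we obtain exact constants for the multivariate Gaussian location model in a range of privacy levels, and for bounded mean functionals in the nonparametric model.

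## 1. Introduction

Suppose that $n$ individuals hold iid observations $X_1,\dots,X_n$ from $P_\theta$, where $\theta$ lies in an open set $\Theta\subseteq\mathbb R^p$. An analyst wants to estimate $\psi(\theta)\in\mathbb R^d$. In the simplest form of local differential privacy, each individual releases one draw from a Markov kernel $Q$ satisfying

$$Q(A|x)\le e^\alpha Q(A|x')\qquad\text{for all }A,x,x'.\tag{1.1}$$

Let $\mathcal Q_\alpha$ be the class of these *mechanisms*, with arbitrary output spaces, and let $I_\theta(Q)$ be the Fisher information of one output. For $p=1$, Steinberger (2024) identifies $[\sup_Q I_\theta(Q)]^{-1}$ as the optimal asymptotic variance among sequentially interactive procedures. He attains it with a two-step maximum likelihood estimator, assuming three derivatives of the density and consistency of that estimator. The case $p>1$ is left open in his Remark 3.6.

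We solve the problem for every $p$ and for a larger class of protocols. The main result, Theorems 3.4 and 4.3 together, is the identity

$$\lim_{c\to\infty}\lim_{n\to\infty}\ \inf\ \sup_{\|\theta'-\theta\|\le c/\sqrt n}\mathbb E_{\theta'}\,\ell\big(\sqrt n(\hat\psi_n-\psi(\theta'))\big)=\inf_{\substack{Q\in\mathcal Q_\alpha\\ I_\theta(Q)\succ0}}\int\ell\;dN\big(0,\dot\psi_\theta I_\theta(Q)^{-1}\dot\psi_\theta^T\big).\tag{1.2}$$

The limit in $n$ may be read as either the lower or the upper limit. The infimum on the left runs over all estimators and all *fully interactive* $\alpha$-private protocols. A single sequence of two-step procedures attains the right side at every $\theta$. Thus, to first order, nothing is gained from further rounds or from questioning an individual twice. We need one derivative of the density, in $L_1$, and the non-private Fisher information may be infinite. No consistency assumption is made.

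The lower bound cannot be obtained by extending the existing proof, because the local asymptotic mixed normality (LAMN) asserted in Theorem 3.3 of Steinberger (2024) is false in general. His scalar efficiency bound is nevertheless correct, and Corollary 4.4 recovers it.

Our argument starts from the posterior densities of the individual observations given the transcript. However much the protocol interacts, their deviations from the prior are pairwise uncorrelated. Their average is therefore close to the prior, so after a small correction they form the rows of a single mechanism in $\mathcal Q_\alpha$. The information of that mechanism is approximately the observed information of the whole transcript.

Section 2 presents two examples that show what changes beyond the known theory. Section 3 contains the lower bounds, Section 4 the efficient procedure, and Section 5 the applications. Auxiliary results and the proofs for Section 5 are in the appendices.

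### 1.1 Related literature

The closest work is Steinberger (2024), whose results we cite by their numbers in the arXiv version. The two-step design, and the observation that privacy makes scores bounded and information equicontinuous, come from there. For a scalar parameter, Kalinin and Steinberger (2025) find the optimal mechanism in the Gaussian location model for small $\alpha$ by a duality argument. Amorino and Gloter (2025, 2026) prove that an optimal mechanism exists and study its structure, building on the staircase mechanisms of Kairouz, Oh and Viswanath (2016). Nam, Park and Lee (2026) treat non-interactive decision problems on finite alphabets. Kormos and van der Vaart (2026) study semiparametric efficiency for a fixed mechanism.

Sharp multivariate constants are known in special problems. Ye and Barg (2017) obtain them for non-interactive estimation of a discrete distribution, using a Gaussian approximation of the posterior. Asi, Feldman and Talwar (2022) show that the PrivUnit mechanism of Bhowmick et al. (2018) is optimal for means on the sphere among non-interactive unbiased procedures. Duchi and Ruan (2024) characterize local minimax risks in general models up to numerical factors.

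Full interaction can reduce sample complexity substantially in some problems (Joseph, Mao, Neel and Roth, 2019). The product form of a transcript's density is standard in communication complexity and is used for privacy by Duchi and Rogers (2019) and Barnes, Chen and Özgür (2020). The latter bound the *expected* information of a transcript and apply the van Trees inequality to squared error. For general losses and for a convolution theorem we need to control the *observed* information. Passing from a quadratic expansion to lower bounds through Gaussian priors is classical (Le Cam and Yang, 2000). Armstrong (2022) proves a related result, that adaptive treatment assignment does not improve first-order efficiency bounds.

### 1.2 Preliminaries and notation

Throughout, $\alpha\in(0,\infty)$ is fixed, $\beta=e^\alpha-1$ and $\kappa=\beta/(\beta+2)$. We write $J$ for an identity matrix, $\preceq$ for the Loewner order and $\rightsquigarrow$ for weak convergence. For a signed measure $\sigma$, we write $\sigma f=\int f\,d\sigma$ and $Q\sigma=\int Q(\cdot|x)\sigma(dx)$, and $\|\sigma\|_1$ is the total variation norm. The letter $N$, without arguments, denotes a standard normal vector.

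#### 1.2.1 Fully interactive protocols

A fully interactive protocol produces a finite or infinite sequence of messages $M_1,M_2,\dots$ with values in countably generated spaces. The index $i_s$ of the $s$th speaker is a measurable function of the earlier messages, and $M_s$ is drawn from a kernel $K_s(\cdot|x_{i_s},M_{1:s-1})$. Kernels that ignore $x_{i_s}$ supply public randomness.

Let $Q^{(n)}(\cdot|x_1,\dots,x_n)$ be the law of the transcript $Z=(M_s)$. The only privacy requirement is that changing one $x_i$ changes the probability of any event by a factor of at most $e^\alpha$. By Lemma A.1, there are then a probability measure $\nu$ and jointly measurable functions $q_i>0$ such that

$$Q^{(n)}(dz|x_1,\dots,x_n)=\prod_{i=1}^nq_i(z|x_i)\,\nu(dz),\qquad q_i(z|x)\le e^\alpha q_i(z|x')\ \text{ for all }z,x,x'.\tag{1.3}$$

We call any kernel of the form (1.3) an *$\alpha$-local protocol*. Sequentially interactive mechanisms are a special case. A *procedure* is an $\alpha$-local protocol together with an estimator $\hat\psi_n(Z)$. Any auxiliary randomness is counted as part of $Z$.

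#### 1.2.2 Models and losses

The sample space $\mathcal X$ is an arbitrary measurable space, and $P_\theta$ has density $p_\theta$ with respect to a $\sigma$-finite measure $\mu$. We use two conditions.

**(C1)** The map $\theta'\mapsto p_{\theta'}\in L_1(\mu)$ is continuous on $\Theta$ and Fréchet differentiable at $\theta$. The $p$ components of its derivative $\dot p_\theta$ are linearly independent in $L_1(\mu)$. The map $\psi$ is differentiable at $\theta$, and $\dot\psi_\theta\in\mathbb R^{d\times p}$ has rank $d$.

**(C2)** Condition (C1) holds at every $\theta$, both derivatives are continuous in $\theta$, and $\theta\mapsto P_\theta$ is injective.

Put $\dot P_\theta=\dot p_\theta\mu$, which has total mass zero, and $\|\dot p_\theta\|_1=\int\|\dot p_\theta\|d\mu$.

Differentiability in quadratic mean implies differentiability in $L_1$, and linear independence then means that the Fisher information is nonsingular. The regularity conditions of Steinberger (2024) imply continuity of $\dot p_\theta$ (his Lemma B.1). If independence fails at some points, one may restrict $\Theta$ to the open set where it holds. The triangular location family satisfies (C2) although its Fisher information is infinite.

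A *loss* is a symmetric function $\ell:\mathbb R^d\to[0,\infty)$ with closed convex sublevel sets that is either bounded, or tends to infinity and grows at most polynomially. Examples are powers of norms and indicators of complements of closed balls. For $V\succ0$ we put $\rho(V)=\mathbb E\,\ell(V^{1/2}N)$.

## 2. Two illustrative examples

### 2.1 One binary variable: mixed normality fails

Let $X\in\{-1,1\}$ have mean $\theta$. For $0<c\le\kappa$, the randomized response mechanism $Q_c\in\mathcal Q_\alpha$ releases a sign $Z$ with $\mathbb E[Z|X]=cX$. At $\theta=0$ its score is $cZ$ and its information is $c^2$.

Let the first $\lfloor n/2\rfloor$ individuals use $Q_\kappa$. The others use $Q_\kappa$ if the first outputs have a positive sum, and $Q_{\kappa/2}$ otherwise. At $\theta=0$ all outputs are independent fair signs. Hence the normalized score and the average conditional information converge jointly to

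$$\Delta=\frac{\kappa N_1+c(N_1)N_2}{\sqrt2},\qquad\Sigma=\frac{\kappa^2+c(N_1)^2}{2},$$

where $c(y)=\kappa$ for $y>0$ and $c(y)=\kappa/2$ otherwise. Mixed normality would require $\mathbb E[\Delta|\Sigma]=0$. Here, however,

$$\mathbb E[\Delta\,|\,\Sigma=\kappa^2]=\kappa/\sqrt\pi.$$

This protocol satisfies all hypotheses of Theorem 3.3 of Steinberger (2024), so that theorem does not hold as stated. Its proof uses contiguity to transfer the limit law of the information to local alternatives. Contiguity preserves convergence in probability, but it need not preserve limit laws. We use neither that theorem nor the convolution theorem deduced from it.

### 2.2 Two binary variables: no mechanism is best

Let $X\in\{-1,1\}^2$ have independent coordinates with means $\theta_1,\theta_2$, and take $\theta=0$. The score of an output is $\mathbb E[X|Z]$.

Each row of a mechanism is a nonnegative combination of staircase patterns $1+\beta\mathbf 1_A$. Therefore $\mathbb E[X|Z]$ is a convex combination of the vectors $\beta\,\mathbb E[X\mathbf 1_A]/(1+\beta P_0(A))$. Checking the subsets $A$ of the four points gives

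$$\operatorname{tr}I_0(Q)\le t^*:=\max\Big\{\kappa^2,\ \frac{2\beta^2}{(4+\beta)^2}\Big\}<2\kappa^2.$$

Randomized response on a single coordinate gives information $\kappa^2$ about that coordinate. A matrix dominating both choices would have trace at least $2\kappa^2$. So there is no Loewner-largest information matrix, which answers a question in Remark 3.6 of Steinberger (2024). The optimal mechanism has to depend on the loss.

For squared error, (1.2) equals $4/t^*$. Indeed, randomized response on a randomly chosen, announced coordinate has information $\kappa^2J/2$, and four-valued randomized response has information $\beta^2(4+\beta)^{-2}J$. The first is optimal for $\beta\le2\sqrt2$ and the second for $\beta\ge2\sqrt2$.

## 3. Asymptotic lower bounds for fully interactive protocols

In this section (C1) holds at a fixed point $\theta$.

### 3.1 The set of private information matrices

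For $Q\in\mathcal Q_\alpha$ we have $Q(A|x)\le e^\alpha QP_\theta(A)$. Hence the score

$$t_{\theta,Q}=\frac{d(Q\dot P_\theta)}{d(QP_\theta)}$$

exists and has norm at most $e^\alpha\|\dot p_\theta\|_1$. Define $I_\theta(Q)=\int t_{\theta,Q}t_{\theta,Q}^T\,d(QP_\theta)$. This is the usual Fisher information when the model is differentiable in quadratic mean.

Let $\mathcal K_\theta$ be the closure of $\{I_\theta(Q):Q\in\mathcal Q_\alpha\}$, and let $\mathcal K_\theta^+$ be its positive definite part. Put

$$V_\theta(\Sigma)=\dot\psi_\theta\Sigma^{-1}\dot\psi_\theta^T,\qquad r^*(\theta)=\inf_{\Sigma\in\mathcal K_\theta^+}\rho(V_\theta(\Sigma)),$$

$$\mathcal V_\theta=\text{closure of }\{V:\ V\succeq V_\theta(\Sigma)\text{ for some }\Sigma\in\mathcal K_\theta^+\}.$$

We abbreviate $V_\theta(I_\theta(Q))$ to $V_\theta(Q)$. By continuity of $\rho$ (Lemma A.2), $r^*(\theta)$ is the right side of (1.2).

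For sets $A_1,\dots,A_L$, let $\mathrm{RR}(A_1,\dots,A_L)$ be the mechanism that draws $l$ uniformly and releases $l$ together with the output of $Q_\kappa$ applied to $2\mathbf 1_{A_l}(x)-1$.

**Lemma 3.1.**

1. The set $\mathcal K_\theta$ is compact and convex, and $\mathcal K_\theta^+\ne\emptyset$. The information matrices of mechanisms with finitely many outputs are dense in $\mathcal K_\theta$.
2. The set $\mathcal V_\theta$ is convex. There is $c_0>0$ such that, for all $\Sigma\in\mathcal K_\theta$ and $\lambda>0$, some $\Sigma'\in\mathcal K_\theta^+$ satisfies
$$V_\theta(\Sigma')\preceq(1+\lambda/c_0)\,V_\theta(\Sigma+\lambda J).\tag{3.1}$$
3. Under (C2), the maps $\theta\mapsto I_\theta(Q)$, $Q\in\mathcal Q_\alpha$, are equicontinuous at every point.

*Proof.* Compactness follows from the bound on the score. Choosing between two mechanisms at random and announcing the choice averages their information matrices, which gives convexity. If we release only the cell of a fine grid that contains $t_{\theta,Q}(Z)$, the score is replaced by its conditional mean given that cell. This gives density.

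By linear independence, the vectors $\dot P_\theta(A)$ span $\mathbb R^p$. If $\dot P_\theta(A_1),\dots,\dot P_\theta(A_p)$ form a basis, then $\mathrm{RR}(A_1,\dots,A_p)$ has information $\Sigma_0\succeq c_0J$ for some $c_0>0$.

For part 2, take $\Sigma'=(\Sigma+\lambda\Sigma_0/c_0)/(1+\lambda/c_0)$. Convexity of $\mathcal V_\theta$ follows from Loewner convexity of matrix inversion.

For part 3, let $a_\theta$ and $b_\theta$ be the densities of $QP_\theta$ and $Q\dot P_\theta$ with respect to $Q(\cdot|x^*)$, for a fixed $x^*$. Then $I_\theta(Q)=\int b_\theta b_\theta^Ta_\theta^{-1}\,dQ(\cdot|x^*)$ and $a_\theta\ge e^{-\alpha}$. The claim follows because the density of $Q\sigma$ is bounded by $e^\alpha\|\sigma\|_1$ for every signed measure $\sigma$. ∎

### 3.2 A quadratic expansion

Let $Q^{(n)}$ be any sequence of $\alpha$-local protocols. Write $R_{n,h}=Q^{(n)}P_{\theta+h/\sqrt n}^n$, with expectation $\mathbb E_{n,h}$, and $L_{n,h}=dR_{n,h}/dR_{n,0}$. If $\theta+h/\sqrt n\notin\Theta$, set $R_{n,h}=R_{n,0}$. With $q_i$ as in (1.3), define

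$$f_i(x)=f_i(z,x)=\frac{q_i(z|x)}{\int q_i(z|y)P_\theta(dy)},\qquad t_i=\dot P_\theta f_i,$$

$$\Delta_n=\frac1{\sqrt n}\sum_{i=1}^nt_i,\qquad\Sigma_n=\frac1n\sum_{i=1}^nt_it_i^T.$$

The function $f_i$ is the posterior density of $X_i$ with respect to $P_\theta$. It satisfies $P_\theta f_i=1$ and $\sup f_i\le e^\alpha\inf f_i$, so $|f_i-1|\le\beta$. In particular, $\Sigma_n$ is uniformly bounded.

**Theorem 3.2.** The following hold.

1. For each $h$, $\log L_{n,h}=h^T\Delta_n-\frac12h^T\Sigma_nh+o_{R_{n,0}}(1)$. The sequences $\mathbb E_{n,0}L_{n,h}^2$ and $\mathbb E_{n,0}\|\Delta_n\|^2$ are bounded. In particular, $R_{n,h}$ is contiguous to $R_{n,0}$.
2. $\mathbb E_{n,0}\operatorname{dist}(\Sigma_n,\mathcal K_\theta)\le Cn^{-1/3}$, where $C$ depends only on $\alpha$ and $\|\dot p_\theta\|_1$, and distance is measured in the spectral norm.

*Proof.* For finite signed measures $\sigma_1,\dots,\sigma_n$ on $\mathcal X$, Fubini's theorem and (1.3) give

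$$\mathbb E_{n,0}\prod_i\sigma_if_i=\int\prod_i\Big(\int q_i(z|x)\sigma_i(dx)\Big)\nu(dz)=\prod_i\sigma_i(\mathcal X).\tag{3.2}$$

Suppose that $\sigma(\mathcal X)=0$. Take $\sigma_i=\sigma_j=\sigma$ for some $i\neq j$, and take all other measures equal to $P_\theta$. Then (3.2) gives $\mathbb E_{n,0}[\sigma f_i\cdot\sigma f_j]=0$. Since $|\sigma f_i|=|\sigma(f_i-1)|\le\beta\|\sigma\|_1$, we obtain

$$\mathbb E_{n,0}\Big(\sum_i\sigma f_i\Big)^2\le n\beta^2\|\sigma\|_1^2.\tag{3.3}$$

*Part 1.* Applying (3.3) to the components of $\dot P_\theta$ bounds $\mathbb E_{n,0}\|\Delta_n\|^2$.

Let $\theta_n=\theta+h/\sqrt n$ and $u_i=(P_{\theta_n}-P_\theta)f_i$. Then $L_{n,h}=\prod_i(1+u_i)$, and $|u_i|\le C_h/\sqrt n$ for a constant $C_h$. The signed measure

$$\varrho_n=P_{\theta_n}-P_\theta-h^T\dot P_\theta/\sqrt n$$

has mass zero and norm $o(n^{-1/2})$, and $u_i=h^Tt_i/\sqrt n+\varrho_nf_i$. By (3.3), $\sum_i\varrho_nf_i\to0$ in $L_2(R_{n,0})$. Uniformly in $z$, we also have $\sum_iu_i^2=h^T\Sigma_nh+o(1)$ and $\sum_i|u_i|^3=o(1)$. Expanding $\log(1+u_i)$ proves the stated expansion.

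For $|u|\le1/4$ we have $(1+u)^2\le(1+2u)e^{2u^2}$. Identity (3.2) with $\sigma_i=2P_{\theta_n}-P_\theta$ gives $\mathbb E_{n,0}\prod_i(1+2u_i)=1$. Thus $\mathbb E_{n,0}L_{n,h}^2\le e^{2C_h^2}$ for large $n$. Contiguity follows from the Cauchy–Schwarz inequality.

*Part 2.* Put $\eta=n^{-1/3}$, $\bar f=n^{-1}\sum_if_i$ and $\omega=(p_\theta+\|\dot p_\theta\|)\mu$. Consider the random set $B=\{x:|\bar f(x)-1|>\eta\}$. Apply (3.3) with $\sigma=\delta_x-P_\theta$, for which $|\sigma f_i|\le\beta$, and then use Chebyshev's inequality and Fubini's theorem. This gives

$$\mathbb E_{n,0}\,\omega(B)\le\frac{\beta^2\omega(\mathcal X)}{n\eta^2}=\beta^2\omega(\mathcal X)\,\eta.\tag{3.4}$$

Now fix $z$ and let $g_i=f_i\mathbf 1_{B^c}+\mathbf 1_B$. Since $\inf f_i\le1\le\sup f_i$, we still have $\sup g_i\le e^\alpha\inf g_i$. The average $\bar g$ of the $g_i$ satisfies $|\bar g-1|\le\eta$ everywhere. Define a kernel with outputs $0,1,\dots,n$ by

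$$Q(i|x)=\frac{g_i(x)}{n(1+\eta/\kappa)}\quad(i\ge1),\qquad Q(0|x)=\frac{1+\eta/\kappa-\bar g(x)}{1+\eta/\kappa}.$$

The last numerator lies between $\eta(1/\kappa-1)$ and $\eta(1/\kappa+1)$. The ratio of these bounds is $e^\alpha$, so $Q\in\mathcal Q_\alpha$.

Output $0$ has probability $O(\eta)$ and bounded score. Therefore

$$I_\theta(Q)=\frac1n\sum_{i=1}^n\frac{(\dot P_\theta g_i)(\dot P_\theta g_i)^T}{P_\theta g_i}+O(\eta).$$

Moreover, $P_\theta g_i\ge e^{-\alpha}$, and both $|P_\theta g_i-1|$ and $\|\dot P_\theta g_i-t_i\|$ are at most $\beta\omega(B)$. Hence $\|I_\theta(Q)-\Sigma_n\|\le C'(\eta+\omega(B))$. Taking expectations and using (3.4) completes the proof. ∎

The limit of $\Sigma_n$ may be random, and its law may depend on $h$, as in Section 2.1. The lower bounds below need only that it lies in $\mathcal K_\theta$.

### 3.3 Private minimax and convolution theorems

Fix $\lambda>0$ and let $\Pi=N(0,\lambda^{-1}J)$. Let $\mathbb M_n(dh,dz)=\Pi(dh)R_{n,h}(dz)$ be the joint law of a random local parameter $H$ and the transcript. Let $\mathbb M_n'$ have the same $Z$-marginal, but with

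$$H\,|\,Z\sim N\big((\Sigma_n+\lambda J)^{-1}\Delta_n,\ (\Sigma_n+\lambda J)^{-1}\big).$$

**Lemma 3.3.** We have $\|\mathbb M_n-\mathbb M_n'\|_1\to0$, and $\operatorname{dist}(\Sigma_n,\mathcal K_\theta)\to0$ in probability under both laws.

*Proof.* The second claim follows from Theorem 3.2, contiguity for each $h$, and dominated convergence.

For the first, fix $a>0$ and put $E_n=\{\|\Delta_n\|\le a\}$ and $\tilde L_{n,h}=\exp(h^T\Delta_n-\frac12h^T\Sigma_nh)$. On $E_n$ we have $\tilde L_{n,h}\le e^{a\|h\|}$. Theorem 3.2 and uniform integrability give

$$\mathbb E_{n,0}\big[|L_{n,h}-\tilde L_{n,h}|\mathbf 1_{E_n}\big]\to0.$$

This expectation is at most $1+e^{a\|h\|}$, which is $\Pi$-integrable. So the measure $\tilde{\mathbb M}_n=\tilde L_{n,h}\mathbf 1_{E_n}\Pi(dh)R_{n,0}(dz)$ is within $o(1)$ of the restriction of $\mathbb M_n$ to $E_n$.

Completing the square shows that $\tilde{\mathbb M}_n$ has the same conditional law of $H$ given $Z$ as $\mathbb M_n'$. Its distance from the restriction of $\mathbb M_n'$ to $E_n$ is thus the distance of the $Z$-marginals, which is $o(1)$. Consequently,

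$$\limsup_n\|\mathbb M_n-\mathbb M_n'\|_1\le2\limsup_n\mathbb M_n(E_n^c).$$

By Theorem 3.2 and Cauchy–Schwarz, $\limsup_nR_{n,h}(E_n^c)\le C_h'/a$ for each $h$. Fatou's lemma and dominated convergence show that the right side tends to zero as $a\to\infty$. ∎

**Theorem 3.4 (local asymptotic minimax bound).** Under (C1), for every loss $\ell$,

$$\lim_{c\to\infty}\liminf_{n\to\infty}\ \inf\ \sup_{\|h\|\le c}\mathbb E_{n,h}\,\ell\big(\sqrt n(\hat\psi_n-\psi(\theta+h/\sqrt n))\big)\ge r^*(\theta),$$

where the infimum is over all $\alpha$-local protocols and all estimators.

*Proof.* Take any sequence of procedures and put $T_n=\sqrt n(\hat\psi_n-\psi(\theta))$. Let $\ell_j\uparrow\ell$ be the Lipschitz losses of Lemma A.2, which satisfy $\ell_j\le j$, and let $\rho_j$ be their Gaussian risks.

By differentiability of $\psi$, the supremum in the theorem is at least

$$\int\ell_j(T_n-\dot\psi_\theta H)\,d\mathbb M_n-j\,\Pi(\|h\|>c)-o(1).$$

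By Lemma 3.3 we may replace $\mathbb M_n$ by $\mathbb M_n'$. Anderson's inequality, applied conditionally on $Z$, bounds the resulting integral below by $\int\rho_j(V_\theta(\Sigma_n+\lambda J))\,d\mathbb M_n'$. Using Lemma 3.3 again, the lower limit of the supremum is at least

$$\min_{\Sigma\in\mathcal K_\theta}\rho_j(V_\theta(\Sigma+\lambda J))-j\,\Pi(\|h\|>c).$$

This bound does not depend on the sequence, so it also holds with the infimum over procedures inside the lower limit.

Let $c\to\infty$ and then $j\to\infty$. By Dini's theorem on the compact set $\mathcal K_\theta$, we obtain the lower bound $\rho(V_\lambda)$, where $V_\lambda=V_\theta(\Sigma_\lambda+\lambda J)$ and $\Sigma_\lambda$ minimizes $\rho(V_\theta(\Sigma+\lambda J))$ over $\mathcal K_\theta$. Monotonicity of $\rho$ and (3.1) give

$$\rho(V_\lambda)\le r^*(\theta)\le\rho\big((1+\lambda/c_0)V_\lambda\big).$$

By Lemma A.2(2), $\rho(V_\lambda)\to r^*(\theta)$ as $\lambda\to0$. ∎

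A sequence of procedures is *regular at $\theta$ with limit $D$* if $\sqrt n(\hat\psi_n-\psi(\theta+h/\sqrt n))\rightsquigarrow D$ under $R_{n,h}$ for every $h$.

**Theorem 3.5 (convolution theorem).** Assume (C1), and consider a sequence of procedures that is regular at $\theta$ with limit $D$. Then $D$ has the law of $W+V^{1/2}N$, where $N$ is independent of $(W,V)$ and $V\in\mathcal V_\theta$ almost surely. If $\mathbb E\|D\|^2<\infty$, then $\operatorname{Var}(D)\in\mathcal V_\theta$.

*Proof.* By regularity and dominated convergence, $T_n-\dot\psi_\theta H\rightsquigarrow D$ under $\mathbb M_n$, and hence under $\mathbb M_n'$. Under the latter law,

$$T_n-\dot\psi_\theta H=W_n+V_\theta(\Sigma_n+\lambda J)^{1/2}N,$$

where $W_n$ is a function of $Z$ and $N$ is independent of $Z$. The matrices are bounded, so $W_n$ is tight. Passing to a subsequence gives $D\sim W_\lambda+V_\lambda^{1/2}N$, with $N$ independent of $(W_\lambda,V_\lambda)$. By Lemma 3.3 and (3.1), $(1+\lambda/c_0)V_\lambda\in\mathcal V_\theta$ almost surely.

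Conditioning on $(W_\lambda,V_\lambda)$ and projecting on a leading eigenvector of $V_\lambda$ shows that

$$\mathbb P(\|D\|\le r)\le\mathbb P(\|V_\lambda\|\le b)+\frac{2r}{\sqrt{2\pi b}}\qquad\text{for all }r,b>0.$$

Thus the family $(V_\lambda)$ is tight, and so is $(W_\lambda)$. A weak limit point as $\lambda\to0$ gives the representation, since $\mathcal V_\theta$ is closed.

Finally, $\operatorname{Var}(D)=\operatorname{Var}(W)+\mathbb EV$, and $\mathbb EV\in\mathcal V_\theta$ because this set is closed and convex. ∎

## 4. Efficiency of a two-step estimator

We now assume (C2). We first construct procedures that work on a compact subset of $\Theta$ and choose from a finite list of mechanisms. We then let the set and the list grow.

### 4.1 Preliminary estimation

**Lemma 4.1.** For each compact $C\subset\Theta$ there is a mechanism $Q^0$ with finitely many outputs such that $I_\theta(Q^0)\succ0$ on $C$. There is also a $C$-valued estimator $\tilde\theta$, based on $n_1$ independent outputs of $Q^0$, such that

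$$\sup_{n_1}\sup_{\theta\in C}\mathbb E_\theta\big\|\sqrt{n_1}(\tilde\theta-\theta)\big\|^r<\infty\qquad\text{for every }r>0.$$

*Proof.* For each $\theta\in C$, choose finitely many sets such that the map sending the parameter to their probabilities has an injective derivative at $\theta$. By continuous differentiability, the derivative stays injective on a ball around $\theta$, and the map has a Lipschitz inverse there. Finitely many such balls cover $C$.

The pairs in $C\times C$ that lie in no common ball form a compact set disjoint from the diagonal. By identifiability and continuity, finitely many further sets separate all these pairs.

Let $Q^0$ be $\mathrm{RR}$ applied to all the sets chosen, and let $F(\theta)$ be its vector of output probabilities. Then $\dot F_\theta$ is injective on $C$, so $I_\theta(Q^0)\succ0$. Also $\|F(\theta)-F(\theta')\|\ge c\|\theta-\theta'\|$ on $C$ for some $c>0$.

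Let $\tilde\theta$ minimize $\|\hat F-F(\cdot)\|$ over $C$, where $\hat F$ is the vector of observed frequencies. Then $\|\tilde\theta-\theta\|\le2c^{-1}\|\hat F-F(\theta)\|$, and Hoeffding's inequality gives the moment bounds. ∎

### 4.2 Choice of the mechanism

The space of continuous matrix functions on $\Theta$ is separable and metrizable under locally uniform convergence. By Lemma 3.1, there is therefore one sequence $Q_1,Q_2,\dots$ of mechanisms with finitely many outputs such that $\{I_\theta(Q_j)\}_j$ is dense in $\mathcal K_\theta$ for every $\theta$.

Choose compact sets $\Theta_k\subset\operatorname{int}\Theta_{k+1}$ with union $\Theta$. For $k\ge2$, put $a_k=k/(k-1)$ and let $Q^0_k$ be the mechanism of Lemma 4.1 for $\Theta_k$. For $j\le k$, let $Q_{j,k}$ use $Q_k^0$ with probability $1/k$ and $Q_j$ otherwise, announcing which. Then $I_\theta(Q_{j,k})\succ0$ on $\Theta_k$, and

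$$V_\theta(Q_{j,k})\preceq a_kV_\theta(Q_j)\qquad\text{whenever }I_\theta(Q_j)\succ0.\tag{4.1}$$

Given a continuous criterion $c(\theta,V)$, the *$k$th two-step procedure* is as follows.

1. The first $n_1=\lceil n/k\rceil$ individuals use $Q_k^0$, which yields $\tilde\theta\in\Theta_k$.
2. The analyst announces a mechanism $\hat Q$ that minimizes $c(\tilde\theta,a_kV_{\tilde\theta}(Q))$ over $Q\in\{Q_{1,k},\dots,Q_{k,k}\}$.
3. The other $n_2=n-n_1$ individuals use $\hat Q$, and the estimator is
$$\hat\psi_{n,k}=\psi(\tilde\theta)+\frac1{n_2}\sum_{i>n_1}\phi_{\tilde\theta,\hat Q}(Z_i),\qquad\phi_{\theta,Q}=\dot\psi_\theta I_\theta(Q)^{-1}t_{\theta,Q}.$$

Each individual speaks once, so the protocol is $\alpha$-private and sequentially interactive. All outputs range over finite sets, so there are no measurability issues.

**Lemma 4.2.** Fix $k$ and let $\theta_n\to\theta$ within $\Theta_k$. Under $\theta_n$, the sequence $\sqrt n(\hat\psi_{n,k}-\psi(\theta_n))$ has bounded moments of every order. Each of its weak limit points is a mixture of the laws $N(0,a_kV_\theta(Q))$, over those $Q$ in the list that minimize $c(\theta,a_kV_\theta(Q))$.

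*Proof.* Discard outputs of probability zero. For each $Q$ in the list, $\phi_{\theta',Q}$ is bounded and continuous in $\theta'\in\Theta_k$. It satisfies

$$\int\phi_{\theta',Q}\,d(QP_{\theta'})=0,\qquad\int\phi_{\theta',Q}\,d(Q\dot P_{\theta'})^T=\dot\psi_{\theta'}.$$

Expand $\psi(\theta_n)$ and $P_{\theta_n}$ around $\tilde\theta$. The first-order terms cancel in the conditional bias given step 1. By uniform differentiability on compact sets, this bias has norm at most $\epsilon(\|\tilde\theta-\theta_n\|)\,\|\tilde\theta-\theta_n\|$, where $\epsilon$ is bounded and $\epsilon(0+)=0$. By Lemma 4.1, $\sqrt n$ times the bias tends to zero in every $L_r$.

Conditionally on step 1, the remaining error is an average of $n_2$ bounded, centered iid vectors. Hoeffding's inequality gives the moment bounds. On $\{\hat Q=Q\}$, their covariance converges in probability to $V_\theta(Q)$. Since $n/n_2\to a_k$, the Lindeberg central limit theorem gives the conditional limit $N(0,a_kV_\theta(Q))$.

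Finally, consistency of $\tilde\theta$ and continuity of the criterion imply that $\mathbb P(\hat Q=Q)\to0$ unless $Q$ is a minimizer at $\theta$. ∎

### 4.3 Asymptotic efficiency

**Theorem 4.3.** Assume (C2).

1. For each loss $\ell$ there is a sequence of two-step procedures such that, whenever $\theta_n\to\theta\in\Theta$,
$$\limsup_{n\to\infty}\mathbb E_{\theta_n}\ell\big(\sqrt n(\hat\psi_n-\psi(\theta_n))\big)\le r^*(\theta).$$
In particular, (1.2) holds at every $\theta$.
2. For each continuous positive definite function $V(\cdot)$ on $\Theta$ there is a sequence of two-step procedures, with randomized estimators, such that under $\theta_n$
$$\sqrt n(\hat\psi_n-\psi(\theta_n))\rightsquigarrow N(0,V(\theta))$$
whenever $\theta_n\to\theta\in\Theta$ and $V(\theta)\in\mathcal V_\theta$.

*Proof.* For part 1 take $c(\theta,V)=\rho(V)$, and put $r_k(\theta)=\min_{j\le k}\rho(a_kV_\theta(Q_{j,k}))$. The loss is continuous almost everywhere and has polynomial growth. By Lemma 4.2 and compactness, the risk of the $k$th procedure therefore converges to $r_k$ uniformly on $\Theta_k$ as $n\to\infty$.

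Choose $k_n\to\infty$ slowly enough that the uniform error on $\Theta_{k_n}$ tends to zero, and use the $k_n$th procedure. If $\theta_n\to\theta$ and $I_\theta(Q_j)\succ0$, then (4.1) gives

$$\limsup_nr_{k_n}(\theta_n)\le\lim_n\rho\big(a_{k_n}^2V_{\theta_n}(Q_j)\big)=\rho(V_\theta(Q_j)).$$

The infimum over these $j$ is $r^*(\theta)$.

For part 2, let $A_+$ denote the positive part of a symmetric matrix $A$. Take $c(\theta,V')=\|(V'-V(\theta))_+\|$, and let $c_k(\theta)=\min_{j\le k}c(\theta,a_kV_\theta(Q_{j,k}))$. Add to $\hat\psi_{n,k}$ centered Gaussian noise with covariance $n^{-1}(V(\tilde\theta)-a_kV_{\tilde\theta}(\hat Q))_+$.

The proof of Lemma 4.2 and the identity $A+(V-A)_+=V+(A-V)_+$ show that all limit points are mixtures of laws $N(0,V(\theta)+E)$, with $0\preceq E\preceq c_k(\theta)J$. Hence the bounded Lipschitz distance between the law of the normalized error and $N(0,V(\theta))$ is at most $\sqrt{d\,c_k(\theta)}+o(1)$, uniformly on $\Theta_k$. Choose $k_n$ as before.

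If $V(\theta)\in\mathcal V_\theta$, then for each $\delta>0$ some $j$ satisfies $V_\theta(Q_j)\preceq V(\theta)+\delta J$. By (4.1), $c_{k_n}(\theta_n)\to0$. ∎

The sequence $k_n$ depends on the model and the criterion, but not on the unknown parameter. We claim no rate for it, and no bound on computing time.

Taking $V(\cdot)$ constant and combining with Theorem 3.5 shows that **$\mathcal V_\theta$ is exactly the set of covariance matrices of limit laws of procedures that are regular at $\theta$.** For a real-valued target, this set has a simple description in terms of a least favorable direction.

**Corollary 4.4.** Assume (C2) with $d=1$ and any $p$. Then $\mathcal V_\theta=[v_\theta,\infty)$, where

$$v_\theta=\max_{u\ne0}\frac{(\dot\psi_\theta u)^2}{\sup_{Q\in\mathcal Q_\alpha}u^TI_\theta(Q)u}.$$

Every regular limit at $\theta$ is the convolution of $N(0,v_\theta)$ with a probability measure. One sequence of two-step procedures is regular with limit $N(0,v_\theta)$ at every $\theta$.

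*Proof.* For $\Sigma\succ0$ we have $1/V_\theta(\Sigma)=\inf\{u^T\Sigma u:\dot\psi_\theta u=1\}$. The right side is concave and nonnegative on $\mathcal K_\theta$, so its suprema over $\mathcal K_\theta^+$ and over $\mathcal K_\theta$ agree. It is an infimum of a function that is linear in $\Sigma$ and convex in $u$, and $\mathcal K_\theta$ is compact and convex. The minimax theorem of Sion (1958) therefore allows us to exchange supremum and infimum, which gives the formula.

The convolution statement follows from Theorem 3.5, since $V\ge v_\theta$. By Lemma 3.1(3), $v_\theta$ is continuous in $\theta$, so Theorem 4.3(2) applies. ∎

## 5. Applications

Both applications use the following mechanism. Let $U$ be uniform on the unit sphere of $\mathbb R^p$, $p\ge2$, and put $G(c)=\mathbb E(U_1-c)_+$. Let $\gamma\in(0,1)$ be the unique solution of

$$\beta\,G(\gamma)=\gamma.$$

Given a unit vector $u$, the *cap mechanism* draws $Z$ on the sphere with density proportional to $1+\beta\mathbf 1\{z^Tu>\gamma\}$. This is PrivUnit (Bhowmick et al., 2018).

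The equation for $\gamma$ can be written as $\beta\,\mathbb E[U_1\mathbf 1\{U_1>\gamma\}]=\gamma(1+\beta\,\mathbb P(U_1>\gamma))$. Hence, for the input $U$,

$$\mathbb E[Z|U]=\gamma U,\qquad\mathbb E[U|Z]=\gamma Z.\tag{5.1}$$

### 5.1 The multivariate Gaussian location model

Let $P_\theta=N(\theta,J)$ on $\mathbb R^p$, and let $m=\sqrt2\,\Gamma(\frac{p+1}2)/\Gamma(\frac p2)$ be the mean of $\|X-\theta\|$.

**Theorem 5.1.** Suppose that $p\ge2$ and $(e^\alpha-1)^2\le2(p-1)$. For $\psi(\theta)=\theta$ and squared Euclidean loss,

$$r^*(\theta)=\frac{p^2}{m^2\gamma^2}.$$

The infimum in (1.2) is attained by applying the cap mechanism to $(X-\theta)/\|X-\theta\|$.

In this range it is thus exactly optimal to discard the distance from the preliminary estimate and privatize only the direction. Every fixed $\alpha$ is covered once $p$ is large enough. The result is a multivariate counterpart of the optimality of the sign mechanism proved by Kalinin and Steinberger (2025). We do not claim that the range is sharp.

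### 5.2 Means in the nonparametric model

Let $g:\mathcal X\to\mathbb R^d$ be bounded and measurable, with range not contained in an affine hyperplane. Let $\mathcal U$ be the class of pairs $(Q,\phi)$, with $Q\in\mathcal Q_\alpha$ and $\phi$ bounded and measurable, such that $\int\phi\,dQ(\cdot|x)=g(x)$ for all $x$.

**Theorem 5.2.** For every probability measure $P$ on $\mathcal X$ and every loss $\ell$,

$$\lim_{\varepsilon\to0}\lim_{n\to\infty}\ \inf\ \sup_{\|P'-P\|_1\le\varepsilon}\mathbb E_{P'}\ell\big(\sqrt n(\hat\psi_n-P'g)\big)=\inf_{(Q,\phi)\in\mathcal U}\rho\big(\operatorname{Var}_{QP}(\phi)\big).$$

The infimum on the left is over all $\alpha$-local protocols and all estimators. The limit in $n$ may be read as either the lower or the upper limit.

Locally, then, neither bias nor interaction improves on the best unbiased randomizer. This extends the optimality result of Asi, Feldman and Talwar (2022), at first order, to all procedures.

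**Corollary 5.3.** Consider estimating the mean of an arbitrary distribution on the unit sphere of $\mathbb R^p$, $p\ge2$. For every $\alpha>0$, $n$ times the minimax mean squared error over all $\alpha$-local protocols and all estimators converges to $\gamma^{-2}$. The average of $Z_i/\gamma$ under the cap mechanism attains this limit.

## Appendix A. Technical lemmas

**Lemma A.1.** Every $\alpha$-private fully interactive protocol has the form (1.3).

*Proof.* Fix $x^*\in\mathcal X$ and let $\nu=Q^{(n)}(\cdot|x^*,\dots,x^*)$. Let $\nu_{i,x}$ be the law of the transcript when the $i$th input is changed to $x$. Take refining finite partitions that generate the transcript $\sigma$-field, and let $A_k(z)$ be the cell of the $k$th partition containing $z$. Define

$$q_i(z|x)=\limsup_{k\to\infty}\frac{\nu_{i,x}(A_k(z))}{\nu(A_k(z))},\qquad 0/0:=1.$$

This function is jointly measurable, satisfies the ratio bound in (1.3) everywhere, and equals $1$ at $x=x^*$. By martingale convergence it is a version of $d\nu_{i,x}/d\nu$.

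To prove the product formula, fix $x_1,\dots,x_n$. Let $k_s$ and $k_s^*$ be the densities of $K_s(\cdot|x_{i_s},M_{1:s-1})$ and $K_s(\cdot|x^*,M_{1:s-1})$ with respect to their average. Jointly measurable versions exist because the message spaces are countably generated (Dellacherie and Meyer, 1982, Theorem V.58). For the first $t$ messages, put

$$b_i=\prod_{s\le t,\ i_s=i}k_s,\qquad b_i^*=\prod_{s\le t,\ i_s=i}k_s^*.$$

Suppose that the inputs are $x_i$ for $i\in S$ and $x^*$ otherwise. With respect to the chain of averaged kernels, $M_{1:t}$ then has density $\prod_{i\in S}b_i\prod_{i\notin S}b_i^*$. By privacy, all these laws are equivalent.

Thus the likelihood ratio of $M_{1:t}$ under $(x_1,\dots,x_n)$ relative to $\nu$ is $\prod_ib_i/b_i^*$, and its $i$th factor is the likelihood ratio under $\nu_{i,x_i}$. These likelihood ratios are bounded martingales in $t$. Letting $t\to\infty$ proves (1.3). ∎

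We use Anderson's (1955) inequality: if $\ell$ is a loss and $Y$ is centered Gaussian, then $\mathbb E\ell(Y+w)\ge\mathbb E\ell(Y)$ for every $w$.

**Lemma A.2.** Let $\ell$ be a loss.

1. The function $\ell$ is continuous Lebesgue almost everywhere. The function $\rho$ is continuous and Loewner increasing on positive definite matrices.
2. For every $b<\infty$, $\ \sup\{\rho((1+\eta)V)-\rho(V):\rho(V)\le b\}\to0$ as $\eta\downarrow0$.
3. There are Lipschitz losses $\ell_j\le j$ with $\ell_j\uparrow\ell$ pointwise.

*Proof.* Every discontinuity of $\ell$ lies on the boundary of a convex set $\{\ell\le r\}$ with $r$ rational, and these boundaries are null. Continuity of $\rho$ follows by dominated convergence applied to the Gaussian densities. Monotonicity follows from Anderson's inequality.

For part 2, $\mathbb E\ell(V^{1/2}N)^2$ is bounded on $\{\rho\le b\}$. This is clear for bounded $\ell$. If $\ell\to\infty$, then $\{\rho\le b\}$ is a bounded set of matrices, and polynomial growth gives the bound. The density of $N(0,(1+\eta)J)$ relative to $N(0,J)$ tends to $1$ in $L_2$, so Cauchy–Schwarz proves the claim.

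For part 3, take $\ell_j(x)=\min\{j,\ \inf_y\max(\ell(y),j\|x-y\|)\}$. This function is symmetric, quasiconvex and $j$-Lipschitz. It increases to $\ell$ by lower semicontinuity. ∎

## Appendix B. Proofs for Section 5

If a random variable $f$ takes values in $[c,e^\alpha c]$ with $c>0$, then for every integrable $Y$,

$$\mathbb E[fY]\le c\,(\mathbb EY+\beta\,\mathbb EY_+).\tag{B.1}$$

### B.1 Proof of Theorem 5.1

By translation, take $\theta=0$. Write $X=RU$, with $R=\|X\|$ independent of $U$, and put $\tau=m\gamma$. By (5.1), the proposed mechanism has score $\mathbb E[X|Z]=\tau Z$ and information $\tau^2J/p$.

Since $\operatorname{tr}\Sigma^{-1}\ge p^2/\operatorname{tr}\Sigma$, it suffices to show that $\operatorname{tr}I_0(Q)\le\tau^2$ for every mechanism with finitely many outputs. Set $\Lambda=2\tau\gamma R-\tau^2$, so that $\mathbb E\Lambda=\tau^2$. We claim that every $f=f(X)$ with $\mathbb Ef=1$ and $\sup f\le e^\alpha\inf f$ satisfies

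$$\|\mathbb E[fX]\|^2\le\mathbb E[f\Lambda].\tag{B.2}$$

Applying (B.2) to $f=Q(z|\cdot)/QP_0(z)$ and averaging over $z$ gives the trace bound.

*Reduction to a scalar inequality.* After a rotation, $\mathbb E[fX]=ae_1$ with $a\ge0$. Let $Y_a=2aX_1-a^2-\Lambda$. Then

$$\mathbb E[fY_a]=a^2-\mathbb E[f\Lambda],\qquad\mathbb EY_a=-(a^2+\tau^2).$$

By (B.1), it is enough to prove $\beta\,\mathbb E(Y_a)_+\le a^2+\tau^2$. By continuity we may assume $a>0$. Define

$$C=\frac{a^2+\tau^2}{2a\tau},\qquad S=\frac{a^2-\tau^2}{2a\tau},\qquad\xi=\frac mR-1.$$

Then $C\ge1$, $S^2=C^2-1$ and $Y_a=2aR\,(U_1-\gamma C-\gamma S\xi)$. Let $\tilde{\mathbb E}$ denote expectation with weight $R/m$. The required inequality becomes

$$\tilde{\mathbb E}\,G(\gamma C+\gamma S\xi)\le C\,G(\gamma).\tag{B.3}$$

Here $\tilde{\mathbb E}\xi=0$. Since $\mathbb E[1/R]=m/(p-1)$ and $m^2\le p$,

$$v:=\tilde{\mathbb E}\xi^2=\frac{m^2}{p-1}-1\le\frac1{p-1}.$$

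*Two bounds.* Fix $C_0>1$. Suppose that $M$ satisfies $G(c+y)\le G(c)+G'(c)y+My^2/2$ for all $y$ and all $c\in[\gamma,C_0\gamma]$. Recall that $G$ is nonincreasing and $1$-Lipschitz, and that $G(\gamma)=\gamma/\beta$.

For $C\le C_0$, the left side of (B.3) is at most $G(\gamma)+\frac12M\gamma^2v(C^2-1)$. For $C\ge C_0$, it is at most

$$G(\gamma)+\gamma\,\tilde{\mathbb E}(S\xi)_-\le G(\gamma)+\tfrac12\gamma\sqrt{v(C^2-1)}.$$

Therefore (B.3) holds for all $C$ provided that

$$\beta\gamma Mv\,(C_0+1)\le2\qquad\text{and}\qquad\beta^2v\le4\,\frac{C_0-1}{C_0+1}.\tag{B.4}$$

*The case $p\ge3$.* The density of $U_1$ is $w_0(1-u^2)^{(p-3)/2}$, where $w_0=\Gamma(\frac p2)/(\sqrt\pi\,\Gamma(\frac{p-1}2))$. The number $\sqrt{2\pi}\,w_0$ is the mean of a $\chi_{p-1}$ variable, so $w_0^2\le(p-1)/(2\pi)$.

Take $M=w_0$ and $C_0=3$. Since $\gamma\le\beta G(0)=\beta w_0/(p-1)$, we have $\gamma M\le\beta/(2\pi)$. The hypothesis gives $\beta^2v\le2$, and both inequalities in (B.4) follow.

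*The case $p=2$.* Now $\beta\le\sqrt2$ and $v=\pi/2-1<0.58$. Also

$$G(1/3)=\frac{\sqrt8-\arccos(1/3)}{3\pi}<0.17,$$

so $\gamma<1/3$. Take $C_0=2$.

The density of $U_1$ is $1/(\pi\sqrt{1-u^2})$, which increases in $|u|$. Its average over any interval with an endpoint in $[0,2/3]$ is at most its average over $[2/3,1]$, which is $3\arccos(2/3)/\pi<1$. Thus $|G'(c+y)-G'(c)|\le|y|$ for $c\in[0,2/3]$, and we may take $M=1$. The left sides in (B.4) are then below $0.83$ and $1.16$, and the right sides are $2$ and $4/3$. ∎

### B.2 Proof of Theorem 5.2

Call the right side $r_g$. We first record two facts.

First, any measurable $r:\mathcal X\to\mathbb R^d$ with $\sup\|r\|\le\delta$ has an unbiased private pair whose estimator is bounded by $d\delta/\kappa$. Draw a coordinate $l$ uniformly, release it with a sign $B$ of mean $\kappa r_l(x)/\delta$, and use the estimator $d\delta Be_l/\kappa$. In particular, $\mathcal U\neq\emptyset$ and $r_g<\infty$.

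Second, if $(Q,\phi)$ is unbiased for a function $\bar g$, then $Q(\cdot|x)\le e^\alpha QP'$ gives

$$|u^T(\bar g(x)-P'\bar g)|^2\le e^{2\alpha}\,u^T\operatorname{Var}_{QP'}(\phi)\,u.$$

By the assumption on the range of $g$, there is thus $c_1>0$ such that

$$\operatorname{Var}_{QP'}(\phi)\succeq c_1J\tag{B.5}$$

for all $P'$ and all such pairs, whenever $\bar g$ is sufficiently close to $g$ in supremum norm.

*Upper bound.* Fix $(Q,\phi)\in\mathcal U$ and use the average of the $\phi(Z_i)$. By the central limit theorem and Hoeffding's inequality, its risk converges to $\rho(\operatorname{Var}_{QP'}(\phi))$ uniformly in $P'$. This covariance is continuous in total variation. Let $\varepsilon\to0$ and then optimize over $\mathcal U$.

*Lower bound.* Fix $\varepsilon>0$ and a small $\delta<\varepsilon/2$. Partition $\mathcal X$ into nonempty measurable cells $B_1,\dots,B_k$ on each of which $g$ has diameter at most $\delta$. Pick $x_j\in B_j$ and set

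$$P_0=(1-\delta)P+\frac\delta k\sum_j\delta_{x_j},\qquad P_w=\sum_jw_jP_0(\cdot|B_j),$$

where $w$ ranges over the open simplex. Let $\bar g$ equal the $P_0$-mean of $g$ on each cell. The target $\psi(w)=P_wg=P_w\bar g$ is affine, and its derivative has rank $d$ for small $\delta$.

Apply Theorem 3.4 to this submodel at $w_0=(P_0(B_j))_j$. Since $\|P_0-P\|_1<\varepsilon$, the lower limit of the minimax risk is at least $\inf_Q\rho(V_{w_0}(Q))$. The infimum is over mechanisms with finitely many outputs and nonsingular information.

Fix such a $Q$, write $V=V_{w_0}(Q)$, and let $\phi=\psi(w_0)+\phi_{w_0,Q}$. The affine functions $w\mapsto\int\phi\,d(QP_w)$ and $\psi$ agree to first order at $w_0$, and hence everywhere. Define $Q'(\cdot|x)=Q[P_0(\cdot|B_j)]$ for $x\in B_j$. Then $Q'\in\mathcal Q_\alpha$, the pair $(Q',\phi)$ is unbiased for $\bar g$, and $\operatorname{Var}_{Q'P_0}(\phi)=V$.

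Now combine two pairs, announcing which is used:

- with probability $1-\delta$, use $Q'$ and the estimator $\phi/(1-\delta)$;
- with probability $\delta$, use the pair constructed above for $r=g-\bar g$, with its estimator divided by $\delta$.

The resulting pair $(Q'',\phi'')$ belongs to $\mathcal U$. Computing second moments gives

$$\operatorname{Var}_{Q''P_0}(\phi'')\preceq\frac V{1-\delta}+C\delta J,$$

with $C$ independent of $Q$ and $\delta$. Since $(1-\delta)P\le P_0$, this and (B.5) imply $\operatorname{Var}_{Q''P}(\phi'')\preceq(1+C'\delta)V$.

Thus $r_g\le\rho((1+C'\delta)V)$ for every $Q$. Lemma A.2(2), with $b=r_g$, yields $\inf_Q\rho(V_{w_0}(Q))\ge r_g-o(1)$ as $\delta\to0$. ∎

### B.3 Proof of Corollary 5.3

By (5.1), the stated estimator is unbiased and has mean squared error at most $1/(n\gamma^2)$ under every distribution.

For the lower bound, let the input $U$ be uniform. Apply (B.1) with $Y=e^TU-\gamma$, for a unit vector $e$, and with $f$ proportional to $Q(A|\cdot)$. Since $\mathbb EY+\beta\,\mathbb EY_+=0$, we get $\|\mathbb E[U|Z\in A]\|\le\gamma$ for every event $A$ of positive probability. Hence $\|\mathbb E[U|Z]\|\le\gamma$ almost surely.

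Every $(Q,\phi)\in\mathcal U$ therefore satisfies

$$1=\mathbb E[U^T\phi(Z)]\le\gamma\,\big(\mathbb E\|\phi(Z)\|^2\big)^{1/2}.$$

As $\mathbb E\phi(Z)=0$, this says that $\operatorname{tr}\operatorname{Var}(\phi)\ge\gamma^{-2}$. Theorem 5.2 at the uniform distribution completes the proof. ∎
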